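\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}{Definition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\ML}{\mathcal{ML}}
\newcommand{\CH}{\mathcal H}
\newcommand{\CS}{\mathcal S}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Can two simple geodesics sound the same? Almost never.}
\author{Claude}
\date{Autonomous unpublished manuscript}

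\begin{document}

\begin{abstract}
We prove that on every orientable hyperbolic surface of finite area, almost every simple closed geodesic is determined by its length, up to the isometries of the surface. We also prove that two homeomorphic but non-isometric surfaces share only a vanishing proportion of their simple lengths. No genericity assumption is made on the metrics. For the modular torus, it follows that Frobenius's unicity conjecture holds for almost all Markov numbers.
\end{abstract}

\maketitle

\section{Introduction}
For closed hyperbolic surfaces, Kac's question about hearing the shape of a drum \cite{Kac} amounts to asking if the lengths of the closed geodesics determine the metric. Vign\'eras \cite{Vigneras} and Sunada \cite{Sunada} showed that they need not, and Wolpert \cite{Wolpert} showed that generically they do. Battista and Souto \cite{BS} recently found the same pattern when one listens to the times at which a random geodesic crosses a multicurve: different surfaces may play the same melodies, but a generic one can be recognized among those of its genus. Arguments like Wolpert's discard countably many analytic subsets of Teichm\"uller space, and with them the surfaces on which coincidences of lengths take place. In this paper we listen to the simple closed geodesics of an arbitrary surface, and ask how many coincidences there can be.

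Let $\Sigma$ be a connected orientable surface of genus $g$ with $n\ge0$ punctures, and suppose that
$$d=6g-6+2n$$
is positive. Hyperbolic metrics on $\Sigma$ are always complete and of finite area. Mirzakhani \cite{Mirzakhani} proved that the number of simple closed geodesics of length at most $L$ for such a metric $X$ is asymptotic to $c_XL^d$ with $c_X>0$. Two geodesics which differ by an isometry have a good reason to be equally long. We are interested in the other pairs.

\begin{defi}
Let $X$ and $Y$ be hyperbolic metrics on $\Sigma$, possibly equal. An {\em accident} is a pair $(\gamma,\gamma')$ of simple closed geodesics, $\gamma$ in $X$ and $\gamma'$ in $Y$, such that $\ell_X(\gamma)=\ell_Y(\gamma')$ but no isometry $X\to Y$ maps $\gamma$ to $\gamma'$.
\end{defi}

Isometries are allowed to reverse orientation. Accidents happen: McShane and Parlier \cite{MP} proved that, although the simple lengths of a generic surface are distinct, every non-constant path in Teichm\"uller space contains a surface on which two of them agree. Our main result is that accidents are always rare.

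\begin{thm}\label{thm main}
Let $X$ and $Y$ be any two hyperbolic metrics on $\Sigma$. The number of simple closed geodesics $\gamma$ in $X$ which have length at most $L$ and belong to some accident $(\gamma,\gamma')$ is $o(L^d)$.
\end{thm}

Let us first take $X=Y$. Denote by $\CS_L(X)$ the set, without multiplicities, of lengths at most $L$ of simple closed geodesics in $X$. Let $G_X$ be the quotient of $\Isom(X)$ by the subgroup preserving every simple closed geodesic.

\begin{cor}\label{cor multiplicity}
For all but $o(L^d)$ of the simple closed geodesics $\gamma$ of length at most $L$ in $X$, there are exactly $|G_X|$ simple closed geodesics of length $\ell_X(\gamma)$. In particular
$$|\CS_L(X)|\sim\frac{c_X}{|G_X|}\,L^d.$$
\end{cor}

By contrast, the full length spectrum always has unbounded multiplicities \cite{Randol}. Whether simple multiplicities are bounded is an open problem, see \cite{Schmutz,MP}. For once-punctured tori they are known to be $O((\log L)^2)$ \cite{DLN}.

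The best known case of this problem comes from number theory. A {\em Markov triple} is a solution in positive integers $a\le b\le c$ of $a^2+b^2+c^2=3abc$, and then $c$ is a {\em Markov number}. The unicity conjecture, stated by Frobenius in 1913, asserts that $c$ determines the triple. It is known for Markov numbers of special forms, such as prime powers; we refer to \cite{Aigner} for its history. Zagier \cite{Zagier} proved that the number of triples with $c\le x$ is asymptotic to $C_Z(\log x)^2$, where $C_Z=0.18\ldots$ Applying Theorem \ref{thm main} to the modular torus we get:

\begin{cor}\label{cor markov}
The unicity conjecture holds for almost all Markov numbers: only $o((\log x)^2)$ Markov triples with $c\le x$ share their largest entry with another triple. In particular, the number of distinct Markov numbers up to $x$ is asymptotic to $C_Z(\log x)^2$.
\end{cor}

We now come back to hearing shapes. Aougab, Lahn, Loving and Xiao \cite{ALLX} conjectured that the simple lengths, with their multiplicities, determine a hyperbolic surface. This was proved for generic surfaces by Baik, Choi and Kim \cite{BCK}, see also Battista, Le Quellec and Souto \cite{BLS}, and it was tested on Sunada pairs in \cite{Maungchang,ALLM}. Theorem \ref{thm main} shows that any positive proportion of the simple lengths is enough.

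\begin{cor}\label{cor two surfaces}
Let $X$ and $Y$ be hyperbolic metrics on $\Sigma$, or closed orientable hyperbolic surfaces of arbitrary genera. If
$$\limsup_{L\to\infty}\frac{|\CS_L(X)\cap\CS_L(Y)|}{|\CS_L(X)\cup\CS_L(Y)|}>0,$$
then $X$ and $Y$ are isometric.
\end{cor}

\begin{rem}
Our proof uses compactness and gives no rate in Theorem \ref{thm main}. It does not settle the unicity conjecture itself, nor the boundedness of simple multiplicities.
\end{rem}

Here is a guide to the paper and to the proof. Section \ref{sec prelim} collects facts on train tracks, whose weights turn curves into lattice points and length into a convex function. In Section \ref{sec cutting} we explain how to zoom in on a typical measured lamination. In Section \ref{sec length} we show that length is exponentially close to a piecewise linear function with polynomially many pieces, and that it nevertheless bends. The first phenomenon is familiar for punctured tori from the work of Zagier \cite{Zagier} and McShane--Rivin \cite{MR}, and in general it is close to ideas of Birman--Series \cite{BirmanSeries} and Thurston \cite{Thurston}. In Section \ref{sec linear} we deduce that most accidents of size $N$ are accounted for by $(\log N)^{O(1)}$ linear maps. So few maps carry much less entropy than there are scales available. In Section \ref{sec proof} we use this to find a scale at which one map almost preserves length on a whole cone, and so reduce Theorem \ref{thm main} to a local rigidity statement. After some trigonometry in Section \ref{sec trig}, we prove that statement in Section \ref{sec rigidity}. It is a relative of the Royden-type theorems for the Thurston metric in \cite{DLRT,Pan}, and its proof ends with the finite rigid sets of Aramayona and Leininger \cite{AL}.

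\section{Preliminaries on train tracks}\label{sec prelim}
In this section we fix notation and recall standard facts. Our reference is \cite{PH}.

A {\em curve} is an isotopy class of essential non-peripheral simple closed curves, and a {\em multicurve} is a disjoint union of curves, parallel copies allowed. We write $\ML$ for the space of measured laminations, $\iota$ for the intersection number, $T_\alpha$ for the Dehn twist along $\alpha$, and $\Map(\Sigma)$ for the extended mapping class group. The {\em height} of a rational number, vector or linear map is the largest absolute value of a numerator or denominator of its entries, in fixed integral bases.

\subsection{Tracks}
A {\em track} is a trivalent complete train track. It is thus birecurrent and its complementary regions are trigons and once-punctured monogons, except on the once-punctured torus, where the complement is a once-punctured bigon. Let $W(\tau)$ be the space of real branch weights satisfying the switch conditions of a track $\tau$, with the $\ell^1$-norm $|x|=|x|_\tau$. Let $V(\tau)$ be the cone of non-negative weights and $\Omega(\tau)=\{x\in V(\tau):|x|\le1\}$.
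\begin{itemize}
\item[(T1)] The cone $V(\tau)$ spans $W(\tau)$, which has dimension $d$. It embeds in $\ML$, its interior as an open set, and its integer points are the multicurves carried by $\tau$. The rays through curves are dense in it. Finitely many such cones cover $\ML$, and there are finitely many tracks up to homeomorphism.
\item[(T2)] In the universal cover of a hyperbolic metric on $\Sigma$, train paths are uniform quasigeodesics. Two of them meet in a connected set, and a bi-infinite one is determined by its endpoints.
\item[(T3)] Multicurves $x,y\in V(\tau)$ can be drawn in minimal position and transversely to the ties of a neighborhood of $\tau$. Smoothing all crossings transversely to the ties produces $x+y$. The number of crossings at which the smoothing turns left from $x$ to $y$, minus the number at which it turns right, is the Thurston form $\omega(x,y)$. This is a non-degenerate alternating bilinear form on $W(\tau)$.
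\end{itemize}
By (T3) we have $|\omega|\le\iota$, and $\omega\equiv\iota$ modulo $2$ on multicurves. It also follows that the continuous homogeneous functions $\ell_X$ and $\iota(\cdot,y)$ are subadditive on $V(\tau)$, and hence convex; compare with \cite{EMM}. The {\em defect}
$$\Delta_X(x,y)=\ell_X(x)+\ell_X(y)-\ell_X(x+y)$$
is therefore non-negative. It vanishes for disjoint multicurves.

\subsection{Crossings}
Each crossing of two multicurves $x,y\in V(\tau)$ determines, up to deck transformations, a pair of train paths in the universal cover. They share a segment with at least one branch. The number of branches in that segment is the {\em $\tau$-overlap} of the crossing. A passage of $x$ and a passage of $y$ over the same branch determine the pair of lifts, so
\begin{equation}\label{eq overlap}
\text{the $\tau$-overlaps of the $\iota(x,y)$ crossings add up to at most }|x|\,|y|.
\end{equation}

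\begin{lem}\label{lem angle}
There is $C=C(X,\tau)$ such that at a crossing of $\tau$-overlap $T$ the geodesics in $X$ meet at an angle of at least $e^{-CT}$.
\end{lem}
\begin{proof}
If the angle is $\theta$, the two train paths stay a bounded distance apart for a time comparable to $\log(1/\theta)$. Disjoint train paths can only do so for a bounded time. Otherwise, by compactness of $\tau$, we would get in the limit two disjoint bi-infinite train paths with the same endpoints, contradicting (T2).
\end{proof}

\subsection{Twists}
If a curve $\gamma$ crosses a curve $\alpha$, then $\frac1nT_\alpha^n\gamma\to\iota(\gamma,\alpha)\alpha$ in $\ML$. Any non-empty open cone in $\ML$ contains a curve $\alpha$ crossing all members of a given finite set of curves. Twisting along $\alpha$ we see that
\begin{equation}\label{eq move}
\text{any finite set of curves can be moved into any open cone by a mapping class.}
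\end{equation}
We say that multicurves $x,y\in V(\tau)$ are {\em coherent} if $\iota(x,y)=|\omega(x,y)|$.

\begin{lem}\label{lem coherent}
Let $\alpha$ be a curve in the interior of $V(\tau)$. All multicurves in some open cone around $\alpha$ are coherent with $\alpha$. If $x$ is coherent with $\alpha$ and $m=\iota(x,\alpha)$, then $x+nm\alpha=T_\alpha^{\pm n}x$ for all $n\ge0$, with a sign independent of $n$.
\end{lem}
\begin{proof}
If all crossings of $x$ with $\alpha$ have the same sign, then adding $\alpha$ performs $\frac1m$ of a twist in an annulus around $\alpha$. This gives the second claim. If two consecutive crossings along $\alpha$ have opposite signs, then the smoothing contains an arc leaving the annulus on the side where it entered, so $\iota(x+\alpha,\alpha)<\iota(x,\alpha)$. Hence, for every integer $r\in W(\tau)$, the multicurve $r+n\alpha$ is coherent with $\alpha$ for large $n$.

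Apply this to finitely many $r$ generating, as a cone, one of the half-spaces $\pm\omega(\cdot,\alpha)\ge0$. By subadditivity, all multicurves in the cone generated by $\alpha$ and these $r+n\alpha$ are coherent with $\alpha$. The two cones so obtained cover a neighborhood of $\alpha$.
\end{proof}

\section{Cutting along leaves}\label{sec cutting}
Fix a track $\tau$. Given $p\in V(\tau)$, replace each branch $e$ by a rectangle of length $1$ and width $p_e$, and glue the rectangles at the switches. This {\em band complex} has horizontal leaves, vertical ties, and a cusp at each switch. The {\em weight} $\mu_w(p)$ of an oriented train path $w$ is the width of the strip of leaves following $w$. If $p$ is a multicurve, this is the number of times it runs through $w$.

We call $p$ {\em generic} if it lies on no rational hyperplane, no leaf joins two cusps, and $\iota(p,y)=0$ holds only when $y$ is a multiple of $p$. Almost every $p$ is generic, by the theorem of Masur and Veech \cite{Masur,Veech}. A generic $p$ has no closed leaves.

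The next lemma is a version of Boshernitzan's property P \cite{Boshernitzan}.

\begin{lem}\label{lem P}
For every $\epsilon>0$ there is $\theta>0$ such that for every $n\ge1$ the following holds for all $p\in\Omega(\tau)$ outside a set of volume $\epsilon$: no train path with $n$ branches has weight in $(0,\theta/n)$.
\end{lem}
\begin{proof}
Transverse recurrence provides positive branch lengths $y=(y_e)$ for which the sides of each trigon satisfy the triangle inequalities. At each switch, lengthen the two small half-branches a little and shorten the large one by the same amount. The inequalities are now strict, so they hold for all $y$ in a small ball. Give the rectangles these lengths, collapse each trigon to a tripod and each punctured region to a segment. We obtain the flat surface $q(p,y)$ of a quadratic differential in a fixed stratum of complex dimension $d$. We count the punctures among its singularities.

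The vertical and horizontal periods of $q(p,y)$ are linear in $p$ and $y$ respectively. Their intersection pairing is the area $\sum p_ey_e$, a bilinear form of rank $d$, so both linear maps are onto. Hence, if $(p,y)$ is uniformly distributed and we rescale to unit area, the law of $q(p,y)$ is absolutely continuous with respect to the Masur--Veech measure. That measure is finite and invariant under the Teichm\"uller flow \cite{Masur,Veech}. So there is $\delta>0$ such that for every $t$, with probability as close to $1$ as we wish, $q(p,y)$ has no saddle connection shorter than $\delta$ after being contracted horizontally and expanded vertically by the factor $t$. The $\frac\delta3$-balls around the singularities are then disjoint standard cones.

The top and the bottom of the strip following a path $w$ with $n$ branches both meet the horizontal boundary of some rectangle. They are thus joined to singularities by horizontal paths of length at most $Cn$. Take $t=10Cn/\delta$. If $0<\mu_w(p)<\delta/10t$, then these two paths and a vertical segment across the strip all lie in one standard cone. This is impossible, because no vertical segment in such a cone has both endpoints on horizontal separatrices.
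\end{proof}

For generic $p$ and an integer $k\ge1$, cut the band complex along the initial segment of length $k+\epsilon_c$ of the leaf issuing from each cusp $c$. The numbers $\epsilon_c\in(0,\frac12)$ are fixed and distinct; they only serve to keep the result trivalent. Collapsing the ties of the cut complex we get a track $\tau_k(p)$, which carries $p$ and is carried by $\tau$. Its train paths have a {\em $\tau$-length}, measured horizontally in the band complex. The carrying map identifies $W(\tau_k(p))$ linearly with $W(\tau)$, and $V(\tau_k(p))$ with a subcone of $V(\tau)$. All generic points in this subcone produce the same cuts. Thus, up to null sets, these subcones form a partition of $V(\tau)$ which gets finer as $k$ grows.

The leaves through a tie of the cut complex are not separated by any cusp of $\tau$ within distance $k$. Since neighboring ties share a leaf, we obtain inductively:
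\begin{itemize}
\item[($*$)] A train path of $\tau_k(p)$ through a tie follows, for $k$ steps in either direction, the same path in $\tau$ as the leaves through that tie.
\end{itemize}
So crossings of multicurves carried by $\tau_k(p)$ have $\tau$-overlap at least $k$. By \eqref{eq overlap} and continuity, $\iota(x,y)\le|x|_\tau|y|_\tau/k$ on $V(\tau_k(p))$. As $p$ is generic,
\begin{equation}\label{eq shrink}
\text{the cones $V(\tau_k(p))$ shrink to the ray through $p$ as $k\to\infty$.}
\end{equation}

\begin{defi}
The track $\tau_k(p)$ is {\em $D$-balanced} if its branches have $\tau$-length at most $Dk$ and its closed train paths have $\tau$-length at least $k/D$.
\end{defi}

\begin{prop}\label{prop balanced}
For every $\epsilon>0$ there is $D$ such that, for every $k$, the track $\tau_k(p)$ is $D$-balanced for all $p\in\Omega(\tau)$ outside a set of volume $2\epsilon$.
\end{prop}
\begin{proof}
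Take $\theta<1$ from Lemma \ref{lem P}, put $D=20/\theta$, and suppose that $p$ is generic and satisfies the conclusion of the lemma for $n=2k+3$ and for $n=\lceil2k/D\rceil$.

Each tie of the cut complex contains the cross-section of a strip following a path with $2k+3$ branches. So each branch of $\tau_k(p)$ has width at least $\theta/(2k+3)$. The total area is at most $1$, and hence its $\tau$-length is at most $Dk$.

Suppose that $\tau_k(p)$ has a closed train path of $\tau$-length less than $k/D$. Its image in $\tau$ is a power of a primitive closed path $w$ with $m<k/D$ branches. By ($*$), the path $w^r$ has positive weight for $r=\lfloor k/m\rfloor$. Following the leaves once around $w$ is a translation of the tie, by a distance $s$ which is positive because there are no closed leaves. Therefore $\mu_{w^j}=\mu_w-(j-1)s$ for $j\le r$, and $\mu_{w^2}>(r-2)s$. The $m$ cyclic permutations of $w$ are distinct paths of weight at least $\mu_{w^2}$, and the weights of all oriented paths with $m$ branches add up to $2|p|\le2$. It follows that $s\le\frac2{m(r-2)}\le\frac4k$. The leaves following $w$ but not $w^2$ have total width $s$, so some path with $\lceil2k/D\rceil\le3k/D$ branches has weight in $(0,4/k]$. This contradicts the choice of $p$.
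\end{proof}

\section{Length is almost piecewise linear}\label{sec length}
For a track $\sigma$, let $\CH_n(\sigma)$ be the set of hyperplanes of $W(\sigma)$ given by an equation in the branch weights with integer coefficients bounded by $n$. Its {\em chambers} are the closures of the pieces into which it cuts $V(\sigma)$. There are $n^{O(1)}$ hyperplanes and $n^{O(1)}$ chambers. The following proposition says that the length function looks the same at all balanced scales.

\begin{prop}\label{prop length}
Given $X$, $\tau$ and $D$, there is $C$ such that the following holds if $\sigma=\tau_k(p)$ is $D$-balanced, and also if $\sigma=\tau$ and $k=1$. Norms are taken in $W(\sigma)$.
\begin{itemize}
\item[(L1)] We have $k|x|/C\le\ell_X(x)\le Ck|x|$ for all $x\in V(\sigma)$.
\item[(L2)] For every $K\ge1$ and every chamber $Q$ of $\CH_{CK}(\sigma)$ there is a linear form $\lambda_Q$ with $|\ell_X(x)-\lambda_Q(x)|\le e^{-Kk}|x|$ for all $x\in Q$.
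\item[(L3)] If $x,y\in V(\sigma)$ are multicurves with $\iota(x,y)>0$, then
$$\Delta_X(x,y)\ge\frac1{|x|^2|y|^2}\exp\left(-Ck\,\frac{|x|\,|y|}{\iota(x,y)}\right).$$
\end{itemize}
\end{prop}

We refer to the hyperplanes and chambers in (L2) as those of {\em level} $K$.

\begin{proof}
Any train path of $\sigma$ with more than a fixed number of branches repeats an oriented branch, and so contains a closed path. Since $\sigma$ is balanced, a path with $n$ branches thus has $\tau$-length comparable to $nk$ if it is closed, or if $n$ exceeds that fixed number. Together with (T2) this gives (L1).

To prove (L2), consider an oriented bi-infinite train path in the universal cover of $\tau\subset X$, with a marked branch. Let $\psi$ be the signed distance between the projections of the ends of that branch to the geodesic with the same endpoints as the path. The sum of $\psi$ over one period of a closed path is the length of its geodesic. By (T2), if two paths agree for $n$ branches on both sides of the marked one, then their endpoints are exponentially close as seen from it, and so are their values of $\psi$. Hence there are $c>0$ and numbers $\psi_w$, indexed by the paths $w$ in $\tau$ with $2n+1$ branches, such that
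$$\ell_X(x)=\sum_w\psi_w\,\mu_w(x)+O(e^{-cn}|x|_\tau).$$
This holds for multicurves, and so on all of $V(\tau)$. When $n$ is a large enough multiple of $Kk$, the error is at most $e^{-Kk}|x|_\sigma$ on $V(\sigma)$. By the first paragraph, each $\mu_w$ is then a fixed linear combination of weights of paths in $\sigma$ with $O(K)$ branches. The weight of such a path is the length of an intersection of intervals whose endpoints are linear forms in the branch weights, with integer coefficients of size $O(K)$. It is therefore linear on the chambers of $\CH_{CK}(\sigma)$.

It remains to prove (L3). By \eqref{eq overlap}, some crossing has $\sigma$-overlap at most $T=|x|\,|y|/\iota(x,y)$. Two paths which part in $\sigma$ lie on opposite sides of a cut, so they part in $\tau$ at the latest when they reach the cusp where the cut began. The $\tau$-overlap of our crossing is thus $O(kT)$, and by Lemma \ref{lem angle} its angle $\theta$ is at least $e^{-O(kT)}$. Let $x_1$ and $y_1$ be the components of $x$ and $y$ through this crossing. Subadditivity gives $\Delta_X(x,y)\ge\Delta_X(x_1,y_1)$. Call the latter number $\eta$; we may assume that $\eta\le1$.

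Minimal position is unique up to isotopy, so $x_1+y_1$ is represented by closed broken geodesics obtained by cutting and pasting the geodesics $x_1$ and $y_1$ at their crossings. Each of them is at most $\eta$ longer than its geodesic representative. An isometry of translation length $l$ moves a point at distance $r$ from its axis by $l'$, where $\sinh\frac{l'}2=\cosh r\,\sinh\frac l2$. Since $l$ is bounded below, lifts of our broken geodesics lie within $O(\sqrt\eta)$ of their axes.

Now take two arcs of a fixed small length centered at the crossing, on lifts of $x_1$ and $y_1$. Each contains a subarc without crossings of length at least a constant times $1/\iota(x,y)$. That subarc is $O(\sqrt\eta)$-close to a lift of the geodesic multicurve $x_1+y_1$, so the whole arc is $O(\iota(x,y)\sqrt\eta)$-close to this lift. The two arcs cross at angle $\theta$, while lifts of a geodesic multicurve do not cross at all. Hence $\theta=O(\iota(x,y)\sqrt\eta)$. Since $\iota(x,y)\le|x|\,|y|$, we get (L3).
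\end{proof}

\section{Equal lengths come in linear families}\label{sec linear}
In this section we use Proposition \ref{prop length} only for $\sigma=\tau$, and $N$ is a large integer. We first show that most of the forms $\lambda_Q$ stay away from zero on integer vectors of size polynomial in $N$. Set
$$Z=\{x\in W(\tau)\text{ integer, with }0<|x|\le N^{d+2}\}.$$
A chamber $Q$ of level $R$ is {\em resonant} if $|\lambda_Q(x)|\le e^{-R/2}$ for some $x\in Z$.

\begin{lem}\label{lem resonant}
There is $R$ with $(\log N)^2\le R\le(\log N)^{O(1)}$ such that the resonant chambers of level $R$ meet $\Omega(\tau)$ in a set of volume $o(1)$.
\end{lem}
\begin{proof}
All levels below are in the stated range. We ignore the points within distance $1/N$ of the hyperplanes involved, which fill a volume of $(\log N)^{O(1)}/N$.

For $x\in Z$ let $E(x,R)\subset\Omega(\tau)$ be the set of points whose chamber $Q$ of level $R$ satisfies $|\lambda_Q(x)|\le e^{-R/3}$. We claim that
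\begin{equation}\label{eq small set}
\operatorname{vol}E(x,R)=O(R^{-1/2}).
\end{equation}
Suppose that $y$ and $y+tx$ lie in $E(x,R)$, with $t>0$. Moving both points by less than $N^{-2}$, we may take $y$ and $t$ rational of height $N^{O(1)}$. By (L2), the convex function $s\mapsto\ell_X(y+sx)$ has difference quotients $O(e^{-R/3})$ over intervals of length $N^{-d-4}$ just before $0$ and just after $t$. Its slope is then $O(e^{-R/3})$ on all of $[0,t]$, whence $\Delta_X(y,y+tx)=O(e^{-R/3})$. Clearing denominators and applying (L3), we obtain
$$t\,|\omega(y,x)|\le\iota(y,y+tx)=O(1/R).$$
The function $\omega(\cdot,x)$ is constant on lines parallel to $x$. Those lines on which it exceeds $R^{-1/2}|x|$ in absolute value therefore meet $E(x,R)$ in sets of diameter $O(R^{-1/2})$. Since $\omega$ is non-degenerate, the other lines fill a slab of width $O(R^{-1/2})$. This proves \eqref{eq small set}.

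Now set $R_0=(\log N)^2$ and $R_{i+1}=R_i^B$ for $i<d$, where $B$ is a large constant. Given $y\in\Omega(\tau)$, let $\lambda_i$ be the form of its chamber of level $R_i$, and let
$$Z_i=\{x\in Z:|\lambda_i(x)|\le e^{-R_i/2}\}.$$
Both $\lambda_i$ and $\lambda_{i+1}$ approximate $\ell_X$ on a ball of radius $1/N$, so $\|\lambda_i-\lambda_{i+1}\|=O(Ne^{-R_i})$ and $Z_{i+1}\subset Z_i$. For each chamber $Q$ of level $R_i$ with $Z_i\ne\emptyset$ choose $x_Q\in Z_i$. If $y\in Q$ and $Z_{i+1}$ spans the same space as $Z_i$, then by Cramer's rule $x_Q$ is a combination of at most $d$ elements of $Z_{i+1}$ with coefficients of size $N^{O(1)}$. Hence $y\in E(x_Q,R_{i+1})$. By \eqref{eq small set}, such points $y$ fill a volume of $R_i^{O(1)}R_{i+1}^{-1/2}$, which is $o(1)$ for large $B$. For the remaining points the dimension of the span of $Z_i$ drops at each step until $Z_i$ is empty. We can thus take $R=R_d$.
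\end{proof}

\begin{prop}\label{prop linear}
Fix tracks $\tau,\tau'$. Let $A\subset V(\tau)$ be a set of curves and let $f$ map $A$ to curves in $V(\tau')$, with $|a|,|f(a)|\le N$ and $\ell_Y(f(a))=\ell_X(a)$ for all $a\in A$. After removing $o(N^d)$ elements, $A$ can be divided into $(\log N)^{O(1)}$ classes on each of which $f$ agrees with a rational linear isomorphism $W(\tau)\to W(\tau')$ of height $N^{O(1)}$.
\end{prop}
\begin{proof}
With $R$ as in Lemma \ref{lem resonant}, sort the elements $a\in A$ according to chambers $Q\ni a$ and $Q'\ni f(a)$ of level $R$. Remove the classes with $Q$ resonant and those which do not span $W(\tau)$. A hyperplane passes within bounded distance of only $O(N^{d-1})$ of our lattice points, so we have removed $o(N^d)$ elements.

Suppose that at most $d+1$ elements $a_i$ of a remaining class satisfy $\sum n_if(a_i)=0$ with integers $n_i=O(N^d)$. We have $|\lambda_Q(a_i)-\lambda_{Q'}(f(a_i))|\le2Ne^{-R}$, and so $|\lambda_Q(\sum n_ia_i)|\le e^{-R/2}$. As $Q$ is not resonant, $\sum n_ia_i=0$. By Cramer's rule, relations of this size span all linear relations among the $f(a_i)$. It follows that $f$ maps a basis contained in the class to a basis, and that it agrees on the whole class with the linear map so defined.
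\end{proof}

\section{Proof of Theorem \ref{thm main}}\label{sec proof}
We now reduce the main theorem to a proposition whose proof occupies the last two sections. From here on $N$ tends to infinity along a sequence, which we will often thin out, and $k=k(N)\ge(\log N)^2$. Note that $N^{O(1)}=e^{o(k)}$.

\begin{defi}
A {\em zoom} on $X$ consists of a track $\sigma$ and a sequence $X_N$ in the $\Map(\Sigma)$-orbit of $X$ such that $\ell_{X_N}$ satisfies {\rm(L1)--(L3)} on $V(\sigma)$, with $k=k(N)$ and with $C$ independent of $N$.
\end{defi}

\begin{prop}\label{prop rigidity}
Let $(\sigma,X_N)$ and $(\sigma',Y_N)$ be zooms on $X$ and $Y$. Let $M_N:W(\sigma)\to W(\sigma')$ be linear isomorphisms and $z_N\in V(\sigma)$ points, all rational of height $N^{O(1)}$. Suppose that
\begin{itemize}
\item[(a)] $z_N$ and $M_Nz_N$ converge to generic points $z\in V(\sigma)$ and $z'\in V(\sigma')$, and
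\item[(b)] for every $K$ we have, uniformly for $y\in V(\sigma)\cap M_N^{-1}V(\sigma')$,
$$\ell_{X_N}(y)-\ell_{Y_N}(M_Ny)=O\big(e^{-Kk}(|y|+|M_Ny|)\big).$$
\end{itemize}
Then for infinitely many $N$ some isometry $X_N\to Y_N$ maps $z_N$ to $M_Nz_N$.
\end{prop}

A set of accidents is a {\em matching} if no two of them have the same first entry or the same second entry.

\begin{prop}\label{prop matching}
The largest matching of accidents of length at most $L$ has $o(L^d)$ elements.
\end{prop}
\begin{proof}
Suppose not. By (T1) there are tracks $\tau,\tau'$ and $\eta>0$ such that for infinitely many $N$ we have a set $A\subset V(\tau)$ of at least $\eta N^d$ curves and an injective map $f:A\to V(\tau')$, where each $(a,f(a))$ is an accident and $|a|,|f(a)|\le N/2$. After shrinking $A$ and $\eta$, we may assume that $a$ and $f(a)$ have norm at least $\eta N$ and lie at distance at least $\sqrt N$ from the boundaries of the cones. We may also assume that $A$ is divided into classes as in Proposition \ref{prop linear}.

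\smallskip
\noindent{\em Choosing a scale.} Choose $a\in A$ uniformly at random and let $M$ be the linear map of its class. Set $p=(a+\xi)/N$ and $p'=(f(a)+\xi')/N$, where $\xi,\xi'$ are independent and uniform in fundamental parallelepipeds of the two integer lattices. The laws of $p\in\Omega(\tau)$ and, since $f$ is injective, of $p'\in\Omega(\tau')$ have densities bounded independently of $N$.

We pigeonhole on entropy, as in the entropy decrement argument of \cite{Tao}. Consider the relative entropy of the law of $\tau_k(p)$ given $M$, with respect to the law of $\tau_k(u)$ for $u$ uniform in $\Omega(\tau)$. Let $H(k)$ be its expectation over $M$. Conditioning on an event of probability $s$ multiplies a density by at most $1/s$, and $M$ takes $(\log N)^{O(1)}$ values. Therefore
$$0\le H(k)\le O(\log\log N).$$
Our partitions are nested, so $H$ is non-decreasing. Define $H'$ in the same way using $p'$, and put $\Lambda=\lceil\log N\rceil$. Among the numbers $k=\Lambda^i$ with $2\le i\le\sqrt{\log N}$ there is then one for which
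$$H(\Lambda k)-H(k)+H'(\Lambda k)-H'(k)=o(1).$$
Fix this $k$, and note that $(\log N)^2\le k\le N^{o(1)}$. By the chain rule and Pinsker's inequality, the following holds with probability $1-o(1)$:
\begin{itemize}
\item[(i)] The law of $\tau_{\Lambda k}(p)$ given $M$ and $\tau_k(p)$ is $o(1)$-close in total variation to the law of $\tau_{\Lambda k}(u)$ for $u$ uniform in $\Omega(\tau)\cap V(\tau_k(p))$. The same is true for $p'$.
\end{itemize}
By Proposition \ref{prop balanced} there is $D$, independent of $N$, such that with probability at least $\frac9{10}$:
\begin{itemize}
\item[(ii)] The tracks $\sigma=\tau_k(p)$ and $\sigma'=\tau'_k(p')$ are $D$-balanced.
\end{itemize}
Identify every track, by a homeomorphism of $\Sigma$, with one of finitely many models. If $\sigma$ is $D$-balanced, then $|x|_\tau$ is comparable to $k|x|_\sigma$ on $V(\sigma)$. So the uniform probability measure on $\Omega(\tau)\cap V(\sigma)$ projects radially to a measure on $\{x\in V(\sigma):|x|_\sigma=1\}$ whose density is bounded above and below in terms of $D$. In each model choose a compact set of generic unit vectors of nearly full measure. Then, with probability at least $\frac12$, we have (i), (ii) and
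\begin{itemize}
\item[(iii)] $p/|p|_\sigma$ and $p'/|p'|_{\sigma'}$ lie in these compact sets.
\end{itemize}

For each $N$ fix such an outcome. Along a subsequence the two models are constant. We call them again $\sigma$ and $\sigma'$, and pull back $X$ and $Y$ to get zooms $(\sigma,X_N)$ and $(\sigma',Y_N)$. The changes of coordinates are integer matrices with entries $O(k)$, so their inverses have height $N^{o(1)}$. In the new coordinates $M$ becomes a map $M_N$ of height $N^{O(1)}$. The point $z_N=\frac kNa$ has norm comparable to $1$ and is $o(1)$-close to $kp$, and likewise $M_Nz_N$ is $o(1)$-close to $kp'$. By (iii), hypothesis (a) of Proposition \ref{prop rigidity} holds along a subsequence.

\smallskip
\noindent{\em Checking hypothesis} (b). We claim first that every open subcone $U$ of $V(\sigma)$ contains, for large $N$, an element of $A$ on which $f$ agrees with $M$. Indeed, by \eqref{eq shrink} there are a generic $y$ and an integer $n$ with $V(\sigma_n(y))\setminus\{0\}\subset U$. This cone fills a proportion of $\Omega(\tau)\cap V(\sigma)$ which is bounded below independently of $N$. The cuts producing it from $\sigma$ have $\tau$-length at most $(n+1)Dk$, so for large $N$ it is a union of cones of the partition given by $\tau_{\Lambda k}$. By (i) it has positive conditional probability. The perturbation by $\xi$ is negligible as before, and the claim follows.

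Now fix $K$ and a chamber $Q\subset V(\sigma)$ of level $K$. The function
$$h(y)=\ell_{Y_N}(M_Ny)-\lambda_Q(y)$$
is homogeneous and subadditive on the convex cone $M^{-1}V(\tau')$, which we view inside $W(\sigma)$. By the claim, there are $r>0$ and, for large $N$, unit vectors $x_0,\dots,x_d\in Q$ in this cone with two properties. First, $\ell_{Y_N}(M_Nx_i)=\ell_{X_N}(x_i)$, so that $|h(x_i)|\le e^{-Kk}$. Second, every point within distance $r$ of $x_0$ is a combination of $x_1,\dots,x_d$ with bounded positive coefficients. For any unit vector $y$ in the cone we get
$$r\,h(y)\ge h(x_0)-h(x_0-ry)\ge-O(e^{-Kk}).$$
Apply this to $y\in Q$ and let $Q$ run over the finitely many chambers. We obtain
$$\ell_{Y_N}(M_Ny)\ge\ell_{X_N}(y)-O(e^{-Kk}|y|)\quad\text{on }V(\sigma)\cap M_N^{-1}V(\sigma').$$
Exchanging the two surfaces gives the other half of (b).

Proposition \ref{prop rigidity} now provides, for some $N$, an isometry $X\to Y$ mapping $a$ to $f(a)$. But $(a,f(a))$ was an accident.
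\end{proof}

We can now finish the proof of the main theorem.

\begin{named}{Theorem \ref{thm main}}
Let $X$ and $Y$ be any two hyperbolic metrics on $\Sigma$. The number of simple closed geodesics $\gamma$ in $X$ which have length at most $L$ and belong to some accident $(\gamma,\gamma')$ is $o(L^d)$.
\end{named}
\begin{proof}
If the surfaces are isometric we may assume that $X=Y$. Whenever the curves of some length form $r\ge2$ orbits under the finite group $\Isom(X)$, pick representatives $\gamma_1,\dots,\gamma_r$ and take the accidents $(\gamma_i,\gamma_{i+1})$, with indices modulo $r$. The number we want to bound is at most $|\Isom(X)|$ times the size of the resulting matching, and Proposition \ref{prop matching} applies.

If the surfaces are not isometric, choose one accident for each common length. This is a matching, so $|\CS_L(X)\cap\CS_L(Y)|=o(L^d)$. By the first case, all but $o(L^d)$ curves of length at most $L$ in $X$ have a length of multiplicity at most $|\Isom(X)|$. The claim follows.
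\end{proof}

\begin{proof}[Proof of the corollaries]
The fixed set of a mapping class in $\ML$ is a finite union of polyhedral cones. By \eqref{eq move} and the Alexander method, it has empty interior unless the class fixes every curve. So only $O(L^{d-1})$ curves of length at most $L$ have non-trivial stabilizer in $G_X$. Corollary \ref{cor multiplicity} now follows from Theorem \ref{thm main} and Mirzakhani's count.

Let $X$ be the modular torus. The $\Isom(X)$-orbits of simple closed geodesics correspond bijectively to Markov triples, in such a way that $2\cosh\frac{\ell_X(\gamma)}2=3c$; see \cite{Cohn,Schmutz}. Theorem \ref{thm main} with $d=2$ and Zagier's count give Corollary \ref{cor markov}.

In Corollary \ref{cor two surfaces}, suppose that the surfaces are not isometric. If they are homeomorphic, then the numerator is $o(L^d)$, while the denominator has order $L^d$ by Corollary \ref{cor multiplicity}. If they are closed of different genera, then the same corollary shows that one of the two sets is negligible compared with the other.
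\end{proof}

\section{Some hyperbolic trigonometry}\label{sec trig}
We need two estimates for metrics in which given curves have length $O(k)$. For sequences of numbers we write $u_N\approx v_N$ if $u_N-v_N=O(e^{-Kk})$ for every $K$.

Let $P$ be a union of disjoint simple closed geodesics and $\gamma$ a closed geodesic crossing it $m\ge1$ times. Consider the successive lifts of $P$ met by a lift of $\gamma$, oriented towards its left. Let $h_j$ be the lengths of the common perpendiculars between consecutive lifts, and $s_j$ the signed distances between consecutive feet. Moving a frame along this broken path gives
\begin{equation}\label{eq trace}
2\cosh\frac{\ell(\gamma)}2=\tr\prod_{j=1}^m
\begin{pmatrix}e^{s_j/2}&0\\0&e^{-s_j/2}\end{pmatrix}
\begin{pmatrix}\cosh\frac{h_j}2&\sinh\frac{h_j}2\\ \sinh\frac{h_j}2&\cosh\frac{h_j}2\end{pmatrix}.
\end{equation}
The right side is a sum of $2^m$ positive terms. Suppose that $m$ is fixed and that $\gamma$ and $P$ have length $O(k)$. Then $e^{-O(k)}\le h_j\le O(k)$ by the collar lemma, and since each term is at most $e^{O(k)}$, also $s_j=O(k)$. If $P$ is a single curve $\alpha$, then the twist $T_\alpha$ adds $\ell(\alpha)$ to every $s_j$. Hence
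\begin{equation}\label{eq twist}
2\cosh\frac{\ell(T_\alpha^n\gamma)}2=\sum_{i=0}^mA_i\,e^{(\frac m2-i)n\ell(\alpha)},\qquad\log A_i=O(k),\qquad\frac{A_0}{A_m}=e^{s_1+\dots+s_m}.
\end{equation}

The first lemma reads the length of $\alpha$ from a rate of decay along a sequence of twists, an idea which is also used in \cite{DLRT}.

\begin{lem}\label{lem rate}
Let $\alpha,\gamma$ be fixed curves which cross, and suppose that their lengths in $X_N$ are comparable to $k$. Fix an integer $s\ne0$ and let $\delta_n$ be the second difference of $n\mapsto\ell_{X_N}(T_\alpha^{sn}\gamma)$. For every sufficiently large fixed $n$ we have
$$\delta_n\ge e^{-O(k)}\quad\text{and}\quad\frac{\delta_{n+1}}{\delta_n}=e^{-|s|\ell_{X_N}(\alpha)}\big(1+O(e^{-k})\big).$$
\end{lem}
\begin{proof}
By symmetry let $s>0$, and write $l=\ell_{X_N}(\alpha)$. If $t=2\cosh\frac\ell2$ is large, then $\ell=2\log t-2t^{-2}+O(t^{-4})$. So \eqref{eq twist} gives, for all large $n$,
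$$\ell_{X_N}(T_\alpha^n\gamma)=mnl+2\log A_0+Be^{-nl}+O(e^{Ck-2nl}),$$
with $C$ independent of $n$. Here $B=2A_1/A_0$ if $m\ge2$, and $B=2(A_0A_1-1)/A_0^2=2\sinh^2(\frac{h_1}2)/A_0^2$ if $m=1$. In both cases $\log B=O(k)$, and the claim follows.
\end{proof}

\begin{lem}\label{lem FN}
There is a finite set $F$ of curves with the following property, shared by all its images under $\Map(\Sigma)$. If $X_N$ and $Y_N$ lie in the $\Map(\Sigma)$-orbits of $X$ and $Y$, and $\ell_{X_N}(\gamma)\approx\ell_{Y_N}(\gamma)=O(k)$ for all $\gamma\in F$, then $X_N=Y_N$ in Teichm\"uller space for all large $N$.
\end{lem}
\begin{proof}
Take a pants decomposition $P=\{\alpha_i\}$, and curves $\beta_i$ which cross $\alpha_i$ once or twice and miss the rest of $P$. Let $F$ consist of the curves $\alpha_i$ and $T_{\alpha_i}^n\beta_i$ for $n=0,1,2$.

When we apply \eqref{eq trace} to $P$ and a simple curve, each $h_j$ is the length of a simple orthogeodesic in a pair of pants. Each $s_j$ is the sum of a Fenchel--Nielsen twist $t_i$, an integer multiple of $\frac12\ell(\alpha_i)$, and two offsets locating the feet of orthogeodesics relative to the seams. The hexagon and pentagon formulas \cite[Chapter 2]{Buser} express the $h_j$ and the offsets in terms of the numbers $e^{\ell(\alpha_i)/2}$. They only involve arithmetic operations, square roots and logarithms, with denominators and arguments of logarithms between $e^{-O(k)}$ and $e^{O(k)}$. So these quantities agree for $X_N$ and $Y_N$ up to $\approx$. Solving the Vandermonde system \eqref{eq twist} for $\gamma=\beta_i$, we see that the same is true for its coefficients. It is then true for $\log(A_0/A_m)$, and hence for $t_i$.

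Write $X_N=\phi_N^*X$. Fix a curve $\gamma$ and put $\gamma_N=\phi_N^{-1}(\gamma)$. This curve has constant length in $X_N$, so by the collar lemma it meets each curve of $F$ only $O(k)$ times. As $F$ fills, its Dehn--Thurston coordinates are $O(k)$. Unless $\gamma_N\in P$, formula \eqref{eq trace} applies to it, with $O(k)$ factors and with integer multiples of size $O(k)$. Passing from $X_N$ to $Y_N$ therefore multiplies each of the positive terms by $1+o(1)$, uniformly. In either case $\ell_{Y_N}(\gamma_N)\to\ell_X(\gamma)$. Since $\gamma$ was arbitrary, $(\phi_N)_*Y_N$ converges to $X$. The orbit of $Y$ is closed and discrete, so this sequence is eventually equal to $X$.
\end{proof}

\section{Local rigidity of the length function}\label{sec rigidity}
In this final section we prove Proposition \ref{prop rigidity}, whose notation and hypotheses we keep throughout. We will show in turn that the maps $M_N$ are bounded, that they are multiples of a single map, that they send curves to curves, and that they are induced by isometries.

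\begin{lem}
The maps $M_N$ and $M_N^{-1}$ are uniformly bounded.
\end{lem}
\begin{proof}
By symmetry it suffices to consider $M_N$. Suppose that along a subsequence $|M_Nu|\to\infty$ and $M_Nu/|M_Nu|\to u'$, for some integer vector $u$. For a small rational $\rho>0$ set
$$y_N^\pm=z_N\pm\frac{\rho\,u}{|M_Nu|}.$$
These points tend to $z$, and their images tend to the interior points $z'\pm\rho u'$ of $V(\sigma')$. Fix $K$. As $z$ lies on no rational hyperplane, both $y_N^\pm$ eventually lie in the same chamber of level $K$. By (L2) and (b),
$$\Delta_{Y_N}(M_Ny_N^+,M_Ny_N^-)=O(e^{-Kk}).$$
The two images have height $N^{O(1)}$. After clearing denominators, (L3) shows that their intersection number is eventually $O(1/K)$, with a constant independent of $K$. Hence $\iota(z'+\rho u',z'-\rho u')=0$, and by convexity $\iota(z'+\rho u',z')=0$. Since $z'$ is generic, $u'=tz'$ with $t\ne0$.

The convex functions $\frac1k\ell_{X_N}$ and $\frac1k\ell_{Y_N}$ are comparable to the norm by (L1), and so uniformly Lipschitz near interior points. It follows that
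$$\frac{\ell_{X_N}(y_N^+)}{\ell_{X_N}(y_N^-)}\to1\quad\text{and}\quad\frac{\ell_{Y_N}(M_Ny_N^+)}{\ell_{Y_N}(M_Ny_N^-)}\to\frac{1+\rho t}{1-\rho t}\ne1.$$
This contradicts (b).
\end{proof}

We may thus assume that $M_N$ converges to an isomorphism. Choose an open convex rational polyhedral cone $U\subset V(\sigma)$ containing $z$, so narrow that the limit maps $\overline U\setminus\{0\}$ into the interior of $V(\sigma')$. Then
\begin{equation}\label{eq agree}
\ell_{X_N}\approx\ell_{Y_N}\circ M_N\quad\text{uniformly on bounded subsets of }U.
\end{equation}
The two functions must bend along the same hyperplanes, and this determines $M_N$ up to scale.

\begin{lem}
Along a subsequence, all $M_N$ are positive multiples of a single integral map $M$.
\end{lem}
\begin{proof}
Let $\mathcal M\subset\Hom(W(\sigma),W(\sigma'))$ be a rational subspace of least dimension containing $M_N$ for infinitely many $N$, and restrict to those $N$. We have to show that $\mathcal M$ is a line. Otherwise it contains rational maps $M'$ and $M''$, with $M'$ invertible, such that $B=(M')^{-1}M''$ is not a scalar. Choose a curve $\gamma\in U$ which is not an eigenvector of $B$, and a rational $t>0$ so small that $t\|B\|<1$ and $y^\pm=\gamma\pm tB\gamma\in U$. If $y^+$ and $y^-$ were disjoint, then both would be multiples of $\gamma$, because their sum is $2\gamma$. So they cross, and (L3) gives a constant $C_0$ with
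\begin{equation}\label{eq bends}
\Delta_{X_N}(y^+,y^-)\ge e^{-C_0k}.
\end{equation}

Let $\CH$ and $\CH'$ be the hyperplanes of level $K=C_0+1$ for $\sigma$ and $\sigma'$. The hyperplanes of $\CH\cup M_N^{-1}\CH'$ have height $N^{O(1)}$. They cut $U$ into a bounded number of cells, each containing a ball of radius $N^{-O(1)}$ around a unit vector. On each cell, (L2) provides one linear form approximating $\ell_{X_N}$ and one approximating $\ell_{Y_N}\circ M_N$. By \eqref{eq agree} they differ by at most $N^{O(1)}e^{-Kk}$. When we pass to an adjacent cell, one of the two forms stays the same, unless the hyperplane we cross lies in $\CH\cap M_N^{-1}\CH'$. So on each closed piece into which these common hyperplanes cut $U$, the function $\ell_{X_N}(y)$ is within $N^{O(1)}e^{-Kk}|y|$ of a linear form.

By \eqref{eq bends}, some common hyperplane must strictly separate $y^+$ from $y^-$. There are thus $\Pi\in\CH$ strictly separating them, and $\Pi'\in\CH'$, with $M_N\Pi=\Pi'$ for infinitely many $N$. By minimality, every element of $\mathcal M$ maps $\Pi$ into $\Pi'$, and therefore $B\Pi\subset\Pi$. Writing $\Pi=\ker\zeta$, we have $\zeta\circ B=b\,\zeta$ for an eigenvalue $b$ of $B$. But then $\zeta(y^\pm)=(1\pm tb)\zeta(\gamma)$ cannot have opposite signs, a contradiction.
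\end{proof}

Write $M_N=q_NM$. The numbers $q_N$ are rational of height $N^{O(1)}$, and they converge to a positive limit.

\begin{lem}\label{lem curves}
For large $N$ the map $M_N$ is independent of $N$, and restricts to a bijection $\gamma\mapsto\gamma'$ from the curves in $U$ to the curves in $MU$. This bijection and its inverse preserve disjointness and the property of being separating. If $\alpha,\gamma\in U$ are coherent curves, then $|\omega(\alpha',\gamma')|=\iota(\alpha,\gamma)$.
\end{lem}
\begin{proof}
For multicurves $x,y\in U$ we have $\Delta_{X_N}(x,y)\approx q_N\Delta_{Y_N}(Mx,My)$. By (L3), each defect is zero if the multicurves in it are disjoint, and at least $e^{-O(k)}$ if they are not. So $M$ preserves disjointness in both directions. A rational point of $U$ is a multiple of a curve exactly when it is not the sum of two disjoint non-proportional rational points of $U$, and likewise in $MU$. We thus have a bijection $\gamma\mapsto\gamma'$ between curves, with
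$$M\gamma=c(\gamma)\gamma'.$$
Curves are primitive lattice vectors. So $c(\gamma)$ is the greatest common divisor of the coordinates of $M\gamma$. It divides $\det M$, and it depends only on $\gamma$ modulo $\det M$.

Let $\alpha,\gamma\in U$ be coherent curves with $m=\iota(\alpha,\gamma)>0$, and let $s$ be a positive multiple of $\det M$. By Lemma \ref{lem coherent}, the points $\gamma_n=\gamma+nsm\alpha=T_\alpha^{\pm sn}\gamma$ are curves in $U$. They satisfy $c(\gamma_n)=c(\gamma)$, and so
$$\gamma_n'=\gamma'+ns\,\frac{m\,c(\alpha)}{c(\gamma)}\,\alpha'.$$
For large $n$ the curve $\gamma_n'$ is coherent with $\alpha'$. It crosses $\alpha'$, so $m'=|\omega(\alpha',\gamma')|$ is positive. Choose $s$ such that
$$s'=s\,\frac{m\,c(\alpha)}{m'\,c(\gamma)}$$
is an integer. Then $\gamma'_{n+1}=T_{\alpha'}^{\pm s'}\gamma_n'$ for large $n$. Now $\ell_{X_N}(\gamma_n)\approx q_Nc(\gamma)\ell_{Y_N}(\gamma_n')$ for each fixed $n$. Comparing ratios of second differences by means of Lemma \ref{lem rate}, we find
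$$s\,\ell_{X_N}(\alpha)=s'\ell_{Y_N}(\alpha')+O(e^{-k}).$$
On the other hand $\ell_{X_N}(\alpha)\approx q_Nc(\alpha)\ell_{Y_N}(\alpha')$. So $q_Nc(\alpha)$ and $s'/s$ differ by $O(e^{-k})$. Having height $N^{O(1)}$, they are eventually equal. In other words
\begin{equation}\label{eq ratio}
\iota(\alpha,\gamma)=q_N\,c(\gamma)\,|\omega(\alpha',\gamma')|.
\end{equation}
Exchanging $\alpha$ and $\gamma$ we also get $c(\alpha)=c(\gamma)$.

Such pairs abound: if $\gamma\in U$ and $\beta$ is any curve crossing $\gamma$, then by Lemma \ref{lem coherent} we can take $\alpha=T_\gamma^n\beta$ with $n$ large. In particular $q_N$ is eventually a constant $q$. Let $m_0=1$ if $g>0$ and $m_0=2$ if $g=0$, so that $\omega$ takes values in $m_0\mathbb Z$ on curves. Suppose that $\gamma$ is non-separating or that $g=0$. Then we can choose $\beta$ with $\iota(\beta,\gamma)=m_0$, and \eqref{eq ratio} gives $qc(\gamma)\le1$. For any other $\gamma$ we choose $\beta$ non-separating and get $qc(\gamma)=qc(\alpha)\le1$. The same argument applied to $M_N^{-1}$ gives the opposite inequality, so $M_N\gamma=\gamma'$ for every curve $\gamma\in U$.

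Finally, if $\gamma$ is non-separating, then by \eqref{eq ratio} some curve meets $\gamma'$ an odd number of times. So $\gamma'$ is non-separating, and the converse holds by symmetry.
\end{proof}

The last ingredient is the rigidity of the curve graph. Two distinct curves are {\em adjacent} if they are disjoint or, when $d=2$, if they meet the least possible number of times. Aramayona and Leininger \cite{AL} proved that {\em every finite set of curves is contained in a finite set $\mathfrak X$ such that each injective adjacency preserving map from $\mathfrak X$ to the set of curves extends to an automorphism of the curve graph}. For $d=2$ one just takes a triangulated polygon in the Farey graph, and for the twice-punctured torus one uses that its curve graph is that of the five-punctured sphere. By the work of Ivanov, Korkmaz and Luo \cite{Ivanov,Korkmaz,Luo}, {\em all automorphisms are induced by mapping classes, except for the twice-punctured torus, where the induced ones are those preserving the set of separating curves and form a subgroup of finite index}. In the exceptional case we add to $\mathfrak X$ finitely many curves witnessing that the other cosets do not preserve this set.

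\begin{proof}[Proof of Proposition \ref{prop rigidity}]
Rescale $M$ so that $M_N=M$ for large $N$. Let $\mathcal G$ be the set of mapping classes which are represented by an isometry $X_N\to Y_N$ for all large $N$. It has at most $|\Isom(X)|$ elements, so the cone
$$U_0=\{y\in U:My=\phi(y)\text{ in }\ML\text{ for some }\phi\in\mathcal G\}$$
is closed in $U$. We claim that it is dense.

Choose $\mathfrak X$ as above containing the set $F$ of Lemma \ref{lem FN}. Given an open subcone $U_1\subset U$, use \eqref{eq move} to find $\psi\in\Map(\Sigma)$ with $\psi(\mathfrak X)\subset U_1$. By Lemma \ref{lem curves}, the map $\gamma\mapsto M\gamma$ is injective on $\psi(\mathfrak X)$ and preserves adjacency; when $d=2$ we use here that any two curves in a cone $V(\sigma)$ are coherent. It also respects the property of being separating. It thus agrees on $\psi(\mathfrak X)$ with a mapping class $\phi$. By \eqref{eq agree},
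$$\ell_{X_N}(\gamma)\approx\ell_{\phi^*Y_N}(\gamma)\quad\text{for all }\gamma\in\psi(F),$$
and these lengths are $O(k)$ by (L1). Lemma \ref{lem FN} shows that $X_N=\phi^*Y_N$ for large $N$. Hence $\phi\in\mathcal G$, and $U_0$ meets $U_1$.

We have proved that $U_0=U$. Since $z_N\in U$ for large $N$, some isometry $X_N\to Y_N$ maps $z_N$ to $M_Nz_N$. This concludes the proof of Proposition \ref{prop rigidity}, and with it the proof of Theorem \ref{thm main}.
\end{proof}

\end{document}
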